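# The Fargues–Scholze and Kaletha parametrizations of supercuspidal representations agree

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a tamely ramified reductive group over a non-archimedean local field whose residue characteristic does not divide the order of the Weyl group. We prove that the Fargues–Scholze parameter of every non-singular supercuspidal representation of $G$ equals Kaletha's parameter, on the whole Weil group. Hence the Fargues–Scholze fibres over irreducible parameters are exactly Kaletha's L-packets. The main step is a geometric computation of Hecke operators near ramified CM points, for arbitrary groups and arbitrary coweights.

## 1. Introduction

Let $F$ be a non-archimedean local field of any characteristic, with residue field $k=\mathbb F_q$ of characteristic $p$. Let $\Gamma\supset W\supset I\supset P$ be its Galois, Weil, inertia and wild inertia groups. Throughout, $G$ is a connected reductive $F$-group that splits over a tame extension, and $p$ does not divide the order of the absolute Weyl group $\Omega$.

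Kaletha showed that an irreducible L-parameter of $G$ factors canonically through the L-group of a double cover of an elliptic maximal torus $S$. He predicted the stable character of its packet in terms of the resulting genuine character [K2, Conj. 4.3]. He also attached a parameter $\varphi^K(\pi)$ to every non-singular supercuspidal $\pi$ [K1, K3], and the predicted formula holds for the resulting packets [FKS]. It is stated as a conjecture in [K2] "because the notion of 'the' local Langlands correspondence is somewhat ambiguous".

Fargues and Scholze [FS] attach a canonical semisimple parameter $\varphi^{FS}(\pi)$ to every irreducible representation. The question is whether the two parametrizations agree.

**Previous results.** They agree for $\mathrm{GL}_n$ over $p$-adic fields [FS, OT] and in depth zero [C, Fu]. Feng [Fe] and Takaya [T] studied representations attached to unramified tori. The strongest general result is due to Cotner and Feng [CF1, CF2]. They prove agreement on the Weil group of a finite unramified extension of $F$, and in particular on inertia. They prove full agreement when $S$ is maximally unramified, and when $G$ becomes $\mathrm{SL}_n$ over an unramified extension.

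For ramified $S$ the image of Frobenius remained undetermined in general. This is where Kaletha's recipe involves Gauss sums and its most delicate signs. We settle the question.

**Theorem A.** *For every non-singular supercuspidal representation $\pi$ of $G(F)$, the parameters $\varphi^{FS}(\pi)$ and $\varphi^K(\pi)$ are $\hat G$-conjugate.*

**Corollary B.**

1. *For every irreducible parameter $\varphi$, the fibre of $\varphi^{FS}$ over $\varphi$ is Kaletha's packet $\Pi_\varphi(G)$. In particular it is non-empty.*
2. *If $F$ and $p$ satisfy the hypotheses of [FKS, §4.4], this fibre carries the stable character predicted by [K2, Conj. 4.3]. It also satisfies the endoscopic character identities of [FKS, Thm. 4.4.4].*
3. *If $F$ is $p$-adic and $G$ is unitary or odd special orthogonal, then $\varphi^K(\pi)$ is the parameter given by the endoscopic classification.*

Part 1 follows from Theorem A and (F1) below, since a representation with irreducible parameter is supercuspidal [FS, I.9.6]. Surjectivity in this generality was previously known after restriction to inertia [CF2, Cor. 1.1.3]. Part 2 then follows from [FKS], and part 3 from [DHKZ, Thm. II].

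**Method.** A parameter normalizing a torus is determined by its extremal weight lines together with certain products between them (§3). When $S$ is totally ramified, we find these lines in the cohomology of small balls in Schubert cells of the $B_{dR}^+$-Grassmannian. The balls reduce to spaces of sections of a Heisenberg group over $\mathbb P^1$. These spaces factor over Galois orbits of roots, as Kaletha's double cover does (§§4–6).

The general case follows by the large-prime strategy of Cotner and Feng (§8). For this we identify the L-embedding produced by Smith localization, including its value on Frobenius (§7).

The use of special affinoids goes back to [BW, IT], and the use of the map $H_c^*\to H^*$ to detect their classes to [M].

## 2. Conventions and quoted results

Coefficients are in $\Lambda=\overline{\mathbb Q}_\ell$, except in §7. We fix $\sqrt q$ and normalize class field theory as in [FS]. The parameter $\varphi^{FS}$ is independent of $\ell$ [S2]. It is compatible with tori, $\mathrm{GL}_n$, twisting, Weil restriction, and maps inducing isomorphisms of adjoint groups [FS, I.9.6].

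For a maximal torus $S$, put $X=X_*(S)=X^*(\hat S)$, and view the set $\Phi$ of roots as linear forms on $X$. An *orbit* $O$ means an orbit of $\Gamma\times\{\pm1\}$ in $\Phi$. The fields $F_\alpha\supset F_{\pm\alpha}$ are as in [K2]. We call $O$ *ramified* if $-\alpha\in I\alpha$ for $\alpha\in O$, and *hyperbolic* otherwise. A hyperbolic orbit is either asymmetric or unramified symmetric.

### 2.1. Kaletha's parameter

A non-singular supercuspidal $\pi$ is a summand of $\operatorname{c-Ind}_K^{G(F)}(\kappa\otimes\omega)$, given by the twisted Yu construction [Y, FKS]. The data include a tame elliptic maximal torus $S$, its point $x$ in the building, and a twisted Levi subgroup $G^0$ in which $S$ is maximally unramified. Here $\kappa$ is the Deligne–Lusztig representation of $G^0(F)_x$ attached to a non-singular depth-zero character $\theta_0$ of $S(F)$. The representation $\omega$ is the twisted Heisenberg–Weil representation.

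Fix a character $\psi$ of $F$ that induces a non-trivial character of $k$. Let $a\in\operatorname{Lie}(S)^*(F)$ be the sum of the generic elements of the datum. For a root $\alpha$ outside $G^0$, the element $a_\alpha=a(H_\alpha)$ has valuation $-r_\alpha<0$.

The restriction of $\omega$ to $S(F)$ is a character times the Weil representation of a symplectic space $\bigoplus_O V_O$. Multiply this Weil representation by the signs $\epsilon_\sharp\epsilon_f$ of [FKS, Def. 3.1], and call the result $\eta=\bigotimes_O\eta_O$. Those definitions and Gérardin's formulas [G] give the following description.

* Let $O$ be hyperbolic. If $V_O=0$, then $\eta_O$ is trivial. Otherwise its trace at any $\gamma$ with $\alpha(\gamma)\not\equiv1$ is $+1$ for asymmetric $O$ and $-1$ for symmetric $O$.
* Let $O$ be ramified. Then $V_O=0$ and $\alpha(\gamma)\equiv\pm1$. The character $\eta_O$ is trivial if the rank one group of $\pm\alpha$ splits over $F_{\pm\alpha}$. Otherwise $\eta_O(\gamma)$ is the sign congruent to $\alpha(\gamma)$.

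Define $\theta$ by $\theta_0\otimes\omega|_{S(F)}=\theta\otimes\eta$. Then
$$\varphi^K(\pi)=j_\chi\circ\varphi_\theta, \tag{2.1}$$
where $j_\chi:{}^LS\to{}^LG$ is the Langlands–Shelstad embedding [LS]. The character $\chi_\alpha$ is trivial for asymmetric $\alpha$ and unramified quadratic for unramified symmetric $\alpha$. For ramified $\alpha$ it is the tame character defined by $a_\alpha$ and a Gauss sum in [K1, (4.7.2)].

This is the normalization of [K1] and [K2, §4.3]. In [K3, FKS, CF1] the character and the $\chi$-data are both modified by a further sign $\epsilon_\flat$, which leaves (2.1) unchanged [FKS, §4.2].

Non-singularity of the datum is equivalent to irreducibility of (2.1). The stabilizer $\Omega_\pi$ of $\theta_0$ in $\Omega(S,G^0)(F)$ is $\operatorname{Cent}(\varphi^K)/\hat S^\Gamma$. If it is trivial, the induced representation is irreducible [K1, K3].

### 2.2. Results of Cotner and Feng

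**(F1)** [CF2, Thm. 1.1.1]. A supercuspidal $\pi$ is non-singular if and only if $\varphi^{FS}(\pi)$ is irreducible. In that case $\varphi^{FS}(\pi)$ and $\varphi^K(\pi)$ are conjugate on the Weil group of some finite unramified extension.

**(F2)** [CF1, Thm. 1.4.2; CF2, Thm. 1.3.1]. Let $\pi$ be non-singular, and let $F_n/F$ be unramified of sufficiently large prime degree $n$. There is a non-singular supercuspidal $\pi_n$ of $G(F_n)$ whose two parameters are the restrictions of the respective parameters of $\pi$.

We make two standard reductions. Embed $Z(G)$ in a tame induced torus, push out $G$, and extend $\theta$. Then twist by an unramified character. Both parametrizations respect these operations. So we may assume that **$Z(G)$ is an induced torus and $\theta$ has finite order**. By (F1), both parameters then have finite image in a finite Galois form of ${}^LG$.

## 3. Recovering a parameter from extremal lines

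### 3.1. Systems of lines

In this subsection $X$ is any $\Gamma$-lattice. Let $\Phi=-\Phi$ be a finite $\Gamma$-stable set of primitive linear forms, no two proportional unless they agree up to sign. A pair $(\lambda,\mu)\in X^2$ is *admissible* in two cases:

* **Type (i):** $\alpha(\lambda)\alpha(\mu)\ge0$ for all $\alpha$.
* **Type (ii):** this inequality fails for exactly one pair $\pm\alpha$, with $\alpha(\lambda)=1$ and $\alpha(\mu)=-1$. We call $\alpha$ the *wall root*.

**Lemma 3.1.** *The group with generators $[\lambda]$, and relations $[\lambda][\mu]=[\lambda+\mu]$ for admissible pairs, is $X$.*

*Proof.* On each closed chamber $\mathcal C$, the map $\lambda\mapsto[\lambda]$ extends to a homomorphism $j_{\mathcal C}$ on $X$. Suppose $\mathcal C,\mathcal C'$ are adjacent along $\alpha$. Then $j_{\mathcal C}=j_{\mathcal C'}$ on $\ker\alpha$.

Choose $\lambda_0$ with $\alpha(\lambda_0)=1$, and $\nu$ far inside the common wall. The pair $(\nu+\lambda_0,\nu-\lambda_0)$ has type (ii). Its relation gives $j_{\mathcal C}(\nu-\lambda_0)=j_{\mathcal C'}(\nu-\lambda_0)$. Hence all the $j_{\mathcal C}$ coincide. ∎

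Let $c$ be a function from $X_\Gamma\times X$ to an abelian group. If
$$c(b+\mu,\lambda)+c(b,\mu)=c(b,\lambda+\mu) \tag{3.1}$$
holds for admissible pairs, then it holds for all pairs. To see this, apply the lemma to the permutations $(b,y)\mapsto(b+\lambda,y+c(b,\lambda))$.

A *system* consists of:

* lines $L(b,\lambda)$, for $b\in X_\Gamma$ and $\lambda\in X$;
* an action of $W$, by maps $w:L(b,\lambda)\to L(b,w\lambda)$;
* equivariant product isomorphisms $L(b+\mu,\lambda)\otimes L(b,\mu)\to L(b,\lambda+\mu)$ for admissible pairs.

Associativity is not required. Multiplying the products by a 2-cocycle $c$ on $X_\Gamma$ does not change the isomorphism class: rescale $L(b,\lambda)$ by $c(\lambda,b)^{\pm1}$. All Koszul signs below are of this kind.

A cocycle $\delta:W\to\operatorname{Hom}(X,\Lambda^\times)$ defines a system $\langle\delta\rangle$. Its lines and products are trivial, and $w$ acts by $(w\lambda)(\delta(w))$.

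**Lemma 3.2.** *If $\langle\delta\rangle\cong\langle1\rangle$, then $\delta$ is a coboundary.*

*Proof.* An isomorphism is a $\Lambda^\times$-valued solution $c$ of (3.1) with $(w\lambda)(\delta(w))=c(b,w\lambda)/c(b,\lambda)$. On $\ker(X\to X_\Gamma)$, the function $c(b,\cdot)$ is a character independent of $b$. Extend it to a character $t$ of $X$. Then $(w\lambda)(\delta(w))=t(w\lambda-\lambda)$. ∎

### 3.2. The system of a Langlands–Shelstad embedding

Return to $S\subset G$. The roots are primitive because $Z(G)$ is connected. Put $d(\lambda)=\sum_{\alpha(\lambda)>0}\alpha(\lambda)$. Let $IC_\lambda$ be the Satake sheaf equal to $\Lambda[d](d/2)$ on the cell $Gr_\lambda$, with its natural Weil descent. Let $V^\lambda$ be the corresponding representation of $\hat G$.

For an admissible pair with sum $\nu$, define $m:IC_\lambda*IC_\mu\to IC_\nu$ by its restriction to $Gr_\nu$. In type (i) it is the identity there. In type (ii), $d(\lambda)+d(\mu)=d(\nu)+2$. The $L^+G$-orbit of $(t^\lambda,t^\nu)$ in the convolution Grassmannian is then a $\mathbb P^1$-bundle over $Gr_\nu$, with fibre the flag variety of the wall root. We restrict to this bundle and integrate along its fibres.

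For $\varphi=j_\chi\circ\varphi_\theta$, the extremal weight lines $V^\lambda_\lambda$ carry the action of $\varphi(W)$ and the products $m$. Call this system $\mathcal E(\varphi)$. The proof below shows that its products are non-zero.

For an orbit $O$, let $X_O$ be the lattice of odd functions $O\to\mathbb Z$. It receives a map from $X$. Choose a gauge $O=O_+\sqcup-O_+$, and let $r_O$ be the Langlands–Shelstad cochain [K2, §3.4]. Define a system $\mathcal K_O$ on $X_O$, with bases $v_\lambda$ independent of $b$, by
$$w\,v_\lambda=(w\lambda)(r_O(w))\prod_{\substack{\alpha\in O_+,\ w\alpha\notin O_+\\ \alpha(\lambda)<0}}(-1)^{\alpha(\lambda)}\ v_{w\lambda}. \tag{3.2}$$
The product $v_\lambda v_\mu$ is $-v_{\lambda+\mu}$ in type (ii) with wall root outside $O_+$, and $v_{\lambda+\mu}$ otherwise.

**Lemma 3.3.**

(a) *$\mathcal E(\varphi)\cong\langle\varphi_\theta\rangle\otimes\bigotimes_O\mathcal K_O$.*

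(b) *The isomorphism class of $\mathcal K_O$ is independent of the gauge.*

(c) *If $w\lambda=\lambda$, then $w$ acts on $v_\lambda$ by $\prod\chi_\alpha(w^{n_\alpha})^{\alpha(\lambda)}$. The product is over the $w$-orbits of roots with $\alpha(\lambda)>0$, and $n_\alpha$ is the length of the orbit.*

*Proof.* Identify $\hat S$ with the pinned torus $\hat T$. The constant term functor gives highest weight vectors $v_{\lambda^+}$. They are permuted by the pinned action, and are multiplicative under $m$ up to Koszul signs [FS, VI.11].

For $\lambda=u\lambda^+$ put $v_\lambda=n(u)v_{\lambda^+}$, where $n$ is the Tits lift. A simple lift $n_i$ sends $v_\lambda$ to $v_{s_i\lambda}$ if $\alpha_i(\lambda)\ge0$, and to $(-1)^{\alpha_i(\lambda)}v_{s_i\lambda}$ otherwise. Induction on length gives (3.2).

A pair of type (ii) is conjugate to $(\lambda^+,s_i\mu^+)$, with sum $\nu=\lambda^++\mu^+-\alpha_i^\vee$. The $\nu$-weight space of the tensor product is spanned by $v_{\lambda^+}\otimes v_{s_i\mu^+}$ and $v_{s_i\lambda^+}\otimes v_{\mu^+}$. Their sum lies in the Cartan component. So $m$ sends them to $c\,v_\nu$ and $-c\,v_\nu$ for some $c\neq0$.

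By its definition, $m$ commutes with type (i) multiplication by dominant weights in $\ker\alpha_i$. Hence $c=c_i$ depends only on $i$, and it is Galois invariant. The map $\hat T^\Gamma\to(\hat T/Z(\hat G))^\Gamma$ is onto, so there is $t\in\hat T^\Gamma$ with $\alpha_i^\vee(t)=c_i^{-1}$. Rescaling $v_\lambda$ by $\lambda^+(t)$ proves (a).

Now apply (a) to $G_O=\operatorname{Res}_{F_{\pm\alpha}/F}\mathrm{PGL}_2$ and its maximal torus $S_O$ with lattice $X_O$. Every gauge is a positive system for this group, and the conjugacy class of $j_\chi$ is independent of that choice. This gives (b).

For $G_O$ the extremal line is a tensor product of lines indexed by the roots with $\alpha(\lambda)>0$. The element $w$ permutes these lines, and $W_{F_\alpha}$ acts on the $\alpha$-th one by $\chi_\alpha^{\alpha(\lambda)}$. This gives (c). ∎

Suppose $\chi$ is unramified and $O_+$ is $I$-stable. In defining $r_O$, choose the coset representatives along each inertia orbit to differ by elements of $I$. Then $r_O|_I=1$, so inertia permutes the $v_\lambda$.

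## 4. Gauss lines

In §§4–6 we assume that **$S/Z(G)$ is anisotropic over $\breve F$**. Then every inertia orbit of roots has sum zero, and $G^0=S$.

### 4.1. The Heisenberg group

Choose $E=\breve F(\varpi_E)$, with $\varpi_E^e=\varpi$ and $p\nmid e$, splitting $S$. Take it so large that each $r_\alpha/2$ is a jump of the root filtration at $x$ over $E$. This is possible because $p$ is odd and $x$ is the barycentre of a tame inertia orbit of special vertices. Let $\tau$ generate $\operatorname{Gal}(E/\breve F)$, and let $\sigma$ be the Frobenius fixing $\varpi_E$.

For a flat complete $O_E$-algebra $D$, let $\mathcal J(D)\subset G(D[1/\varpi])$ be generated by the root groups of depth $r_\alpha/2$ and the groups $\alpha^\vee(1+\varpi^{r_\alpha}D)$. Each set $\{\alpha:r_\alpha\le r\}$ is a Levi subsystem. The commutator relations therefore give the usual triangular decomposition of $\mathcal J$. They also show that modulo $\varpi_E$ only opposite root groups fail to commute.

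Put
$$\mathbf V=\bigoplus_\alpha\mathfrak g_\alpha(E)_{x,r_\alpha/2}/\mathfrak g_\alpha(E)_{x,r_\alpha/2+},\qquad\langle y,y'\rangle=a([y,y'])\in\bar k.$$
Let $\mathbf H=\mathbf V\times\mathbb G_a$, with law $(y,z)(y',z')=(y+y',z+z'+\frac12\langle y,y'\rangle)$. Reducing the root coordinates and applying $a$ to the toral part gives a homomorphism $\mathcal J(D)\to\mathbf H(D/\varpi_E)$.

Choose representatives in $S(\breve F)$ for the classes $b\in B(S)=X_\Gamma$, with $1$ representing $0$. Put $\sigma_b=\operatorname{Ad}(b)\sigma$. Let $J_b\subset\mathcal J(O_E)$ and $H_b\subset\mathbf H(\bar k)$ be the groups fixed by $\tau$ and $\sigma_b$.

For the inner form $G_b$, let $\eta_b$ be the Heisenberg–Weil representation of $S(F)\ltimes H_b$ with central character $\psi$, normalized on $S(F)$ as in §2.1. Yu's construction gives irreducible supercuspidals
$$\pi_b=\operatorname{c-Ind}_{S(F)J_b}^{G_b(F)}(\theta\otimes\eta_b),\qquad\pi_0=\pi.$$

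### 4.2. The varieties

Let $b'=b+\lambda$. Let $\mathbb P^1_{\bar k}$ have coordinate $v$, on which $\tau$ acts as it does on $\varpi_E$. In §5 a modification of $S$-bundles will give a $\tau$-equivariant map $\bar g$ from $\mathbb P^1\smallsetminus\mu_e$ to the torus acting on $\mathbf V$, well defined up to $S(F)$. It satisfies
$$\operatorname{ord}_{v=1}\alpha(\bar g)=\alpha(\lambda),\qquad\bar g(0)\,\sigma_b=\sigma_{b'}\,\bar g(\infty).$$

Put $N=\mathbf V\otimes\mathcal O_{\mathbb P^1}$ and $N'=\bar gN$. Both are trivial bundles. Let $\mathbf Z_\lambda$ be the space of $\tau$-equivariant maps $h=(y,z):\mathbb P^1\smallsetminus\mu_e\to\mathbf H$ that factor near $\mu_e$ as $h_1\cdot\bar g(h_2)$, with $h_1,h_2$ regular.

Equivalently, $y\in H^0(N+N')^\tau$, and for a local decomposition $y=y_1+y_2$ the function $z-\frac12\langle y_1,y_2\rangle$ is regular. So $h$ is determined by $y$ and $z(\infty)$. The residue theorem gives
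$$z(\infty)-z(0)=Q(y):=\tfrac12\sum_{\zeta\in\mu_e}\operatorname{Res}_\zeta\langle y_1,y_2\rangle\frac{dv}{v}.$$
Define
$$Z_\lambda=\{h\in\mathbf Z_\lambda:h(0)=\sigma_{b'}h(\infty)\},\qquad\bar B_\lambda=(N/N\cap N')^\tau\cong\mathbb A^{d(\lambda)}.$$
The group $H_{b'}$ acts on $Z_\lambda$ on the left, and $H_b$ acts on the right through $\bar g$. The map $h\mapsto y_1$ makes $\mathbf Z_\lambda$ an $\mathbf H^\tau$-torsor over $\bar B_\lambda$. By Lang's theorem it makes $Z_\lambda$ an $H_b$-torsor. Let $\mathcal L$ be the local system attached to $\eta_b$. With $d=d(\lambda)$, put
$$\mathcal G(b,\lambda)=\operatorname{Hom}_{H_{b'}}\big(\eta_{b'},H^d_c(\bar B_\lambda,\mathcal L)(d/2)\big).$$
The action of $S(F)$ on $\eta_b$ identifies the spaces obtained from different choices of $\bar g$. The group $W$ acts by transport of structure. It fixes $v$, and acts on the two copies of $\mathbf H$ through $\tau,\sigma_b$ and $\tau,\sigma_{b'}$.

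For an admissible pair with sum $\nu$, put $N''=\bar g_\lambda\bar g_\mu N$. Given $(h,h')\in Z_\lambda\times Z_\mu$, the product $h\cdot\bar g_\lambda(h')$ lies in $Z_\nu$ exactly when its vector part lies in $N+N''$. This condition defines a closed subvariety
$$\bar Y\subset Z_\lambda\times^{H_{b+\mu}}\bar B_\mu.$$
Its maps to $\bar B_\lambda$ and $\bar B_\nu$ identify $\bar Y$ with $(N/N\cap N'\cap N'')^\tau$.

In type (i), $\bar Y$ is the whole space and is isomorphic to $\bar B_\nu$. In type (ii) it is a hypersurface and an $\mathbb A^1$-bundle over $\bar B_\nu$. We define the products on $\mathcal G$ by restricting to $\bar Y$ and integrating along the fibres.

**Proposition 4.1.**

(a) *$H_c^*(\bar B_\lambda,\mathcal L)$ is concentrated in degree $d$. It is isomorphic to $\eta_{b'}$ as a representation of $S(F)\ltimes H_{b'}$.*

(b) *Its cup product pairing with $H^d_c(\bar B_\lambda,\mathcal L^\vee)$ is non-zero.*

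(c) *$\mathcal G$ is a system, and $\mathcal G\cong\bigotimes_O\mathcal G_O$, where $\mathcal G_O$ is defined using only the roots in $O$.*

(d) *For hyperbolic $O$, $\mathcal G_O\cong\mathcal K_O$.*

*Proof.* All the constructions are products over orbits, with the central coordinates added. By the Künneth formula we may treat one orbit at a time.

**Part (a) implies (b).** Consider the rank one sheaf $\mathcal F=\psi(Q)$ on the commutative affine group $Z^0=Z_\lambda/k$. Push $\mathcal F\boxtimes\mathcal F^{-1}$ forward along the difference map. On each fibre this sheaf is a character sheaf up to a constant. So the direct image is a local system in degree $2d$, on the closed subgroup over which that character sheaf is trivial on the identity component.

By (a), this local system has a non-zero compactly supported section. The subgroup is therefore finite. Hence restriction to the diagonal maps onto $H_c^{2d}(Z^0)$, which proves (b).

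**Ramified orbits.** Here $\mathbf V^\tau=0$, so $y(0)=y(\infty)=0$ and $Z^0=\bar B_\lambda$. By the residue theorem, the bilinear form of $Q$ is $\sum\operatorname{Res}\langle y_1,y_2'\rangle\,dv/v$. This is the perfect pairing between the $\tau$-invariants of $N/N\cap N'$ and of $N'/N\cap N'$. The cohomology is therefore a line in degree $d$.

An element of $S(F)$ acting by $-1$ on $\mathbf V$ acts on this line by $(-1)^d$, by the fixed point formula [DL, Thm. 3.2]. The image of $\lambda$ in $B(S_O)=\mathbb Z/2$ is $d\bmod2$. The non-trivial class exchanges the split and non-split rank one groups. Comparing with §2.1 gives (a).

In type (ii), the quadratic form on the hyperplane $\bar Y$ descends along the fibre line. So $\bar Y$ is the orthogonal complement of an isotropic line. Off $\bar Y$, the form is affine and non-constant along the translates of that line. Restriction to $\bar Y$ is therefore an isomorphism on cohomology, which gives (c).

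**Hyperbolic orbits.** Let $f$ be the residue degree of $F_{\pm\alpha}/F$, and take $O_+=\bigcup_{0\le i<f}\sigma^iI\alpha$. This gauge splits $\mathbf V=\mathbf V_+\oplus\mathbf V_-$, and likewise $N$ and $N'$.

The symplectic automorphisms of $\mathbf V$ that preserve each root line and commute with $\tau$ form a torus $\mathbf T$. By Lang's theorem for $\mathbf T$, we may identify every $\sigma_b$ with $\sigma$. Then $\bar g$ is determined by $\lambda$ up to $\mathbf T^\sigma$, which acts on $\eta$.

Thus $\mathcal G_O$ is independent of $b$. It makes sense on the whole sublattice $X_O^0\subset X_O$ of functions with sum zero on each inertia orbit. These orbits have at least three elements, since they sum to zero and contain no opposite roots. So §3.1 applies to $X_O^0$.

*Step 1: a model of $\eta$.* Put $\mathbf L=\mathbf V_+^\tau$ and $\Xi=\{h\in\mathbf H^\tau:h^{-1}\sigma h\in\mathbf L\}$. This is the Artin–Schreier cover of $\{y:\sigma y-y\in\mathbf L\}$ given by $\frac12\langle y,\sigma y\rangle$. We claim that $H_c^*(\Xi)_\psi$ is $\eta$, placed in one degree. This is clear if $\mathbf V^\tau=0$, so assume otherwise.

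For asymmetric $O$, the base is $\mathbf L\times\mathbf V_-^{\tau,\sigma}$ and the cover splits. The cohomology has dimension $q^f$ and even degree.

For symmetric $O$, the base is $\mathbb A^f$, with coordinates the positive components of $y$. If $u$ is the last of them, the function telescopes modulo Artin–Schreier coboundaries to $\langle u,\sigma^fu\rangle=cu^{q^f+1}$, with $c\ne0$. The cohomology has dimension $q^f$ and odd degree.

In both cases a non-trivial element of $\mathbf T^\sigma$ fixes only $y=0$, so its alternating trace is $1$. Comparison with §2.1 proves the claim.

*Step 2: a basis of $\mathcal G_O$.* We have
$$Z_\lambda\times^H\Xi=\{h\in\mathbf Z_\lambda:h(0)^{-1}\sigma h(\infty)\in\mathbf L\}.$$
This is the Artin–Schreier cover of $\{y:\sigma y(\infty)-y(0)\in\mathbf L\}$ given by $-Q(y)+\frac12\langle y(0),\sigma y(\infty)\rangle$.

Let $\mathbf M_\lambda$ be the space of sections in $H^0(N_++N'_+)^\tau$ that vanish at $\infty$. It maps isomorphically onto $(N_+/N_+\cap N'_+)^\tau$ and has dimension $d/2$. By the residue theorem, translating $y$ by $m\in\mathbf M_\lambda$ changes the function by
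$$-\sum_{\beta\in O_+}\ \sum_{\text{poles of }y_{-\beta}}\operatorname{Res}\langle m_\beta,y_{-\beta}\rangle\frac{dv}v.$$
This linear form in $m$ vanishes exactly when $y_-$ has no poles. The cover over that locus is $\Xi\times\mathbf M_\lambda$.

So restriction to $\Xi\times\mathbf M_\lambda$, followed by integration over $\mathbf M_\lambda$, is an isomorphism on $\psi$-cohomology. It is equivariant for $\mathbf T^\sigma\ltimes H$. This proves (a), and gives bases $e_\lambda$ of the lines of $\mathcal G_O$. Inertia preserves the construction, so it permutes the $e_\lambda$.

*Step 3: products.* View $\mathbf M_\mu$ inside $H^0(N'+N'')$. The functional dual to $e_\lambda\otimes e_\mu$ is restriction to $\Xi\times\mathbf M_\lambda\times\mathbf M_\mu$ followed by integration. In type (i), and in type (ii) with wall root in $O_+$, this subvariety is the full preimage of $\Xi\times\mathbf M_\nu$ under the product map. So $e_\lambda e_\mu=e_\nu$.

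Suppose the wall root is not in $O_+$. Then $\mathbf M_\nu$ is a hyperplane $u'=0$ in $\mathbf M_\lambda\times\mathbf M_\mu$. The fibres of the product map are the lines $(y+un,y'-un)$. Here $n$ is a negative section of $(N+N')\cap(N'+N'')$ vanishing at $\infty$.

Consider the left translates by $\Xi$ of the pairs $(m+un,m'-un)$. There the Artin–Schreier function is that of $\Xi$ plus a quadratic form in $(m,m',u)$. This form vanishes on $u=0$ and on $u'=0$, so it equals $cuu'$ for some $c$.

The two functionals to be compared are integration over the two axes of the $(u,u')$-plane. Their sum is the fibre at $0$ of integration along $uu':\mathbb A^2\to\mathbb A^1$. It factors through $H^0_c$ of a local system on $\mathbb A^1$, which is zero. Hence $e_\lambda e_\mu=-e_\nu$. This proves (c), and the products agree with those of $\mathcal K_O$.

*Step 4: Frobenius.* By Lemma 3.1, the actions of $W$ on $\mathcal G_O$ and $\mathcal K_O$ differ by an unramified cocycle. Its class is a character of the $\sigma$-invariants in $(X_O^0)_I$.

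These coinvariants consist of $f$ copies of $\mathbb Z/e'$, where $e'=|I\alpha|$, permuted cyclically by $\sigma$. Choose $w_0$ of degree $f$ stabilizing $\pm\alpha$. It acts on the first copy by $\pm q^f$. Here and below, the upper sign refers to asymmetric $O$.

An invariant class $i\ne0$ is represented by the $\lambda$ with value $1$ on $\tau^i\alpha$ and $-\alpha$, value $-1$ on their negatives, and value $0$ elsewhere. For asymmetric $O$, the element $w=w_0$ fixes these two roots. For symmetric $O$, the element $w=\tau^iw_0$ exchanges them. It therefore suffices to compare the actions of $w$ at this $\lambda$.

By Lemma 3.3(c), $w$ acts on $\mathcal K_O$ by $\pm1$. It defines an $\mathbb F_{q^f}$-structure on the surface $Z_\lambda$. We must show that geometric Frobenius acts on the Gauss line, before the Tate twist, by $c=\pm q^f$.

If $\mathbf V^\tau=0$, then $Q$ is a non-degenerate binary form whose isotropic lines correspond to the two roots. It is split or anisotropic respectively, and its Gauss sum is $\pm q^f$.

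Suppose $\mathbf V^\tau\ne0$. A rational point of $Z^0$ satisfies $y(0)=y(\infty)$. Each root component of $y$ is a rational function of degree at most one in $v^{e/e'}$, so it is constant. There are thus $q^{2f}$ rational points. The points of $Z_\lambda$ above them form $H$ and are all rational.

Frobenius acts on $H_c^2(Z_\lambda)_\psi\cong\eta\otimes\eta^\vee$ as $c\,(1\otimes\gamma)$, for some $\gamma\in\mathbf T^\sigma$ independent of $\psi$. The trace formula gives $c\,q^f\operatorname{tr}\eta^\vee(\gamma)=q^{2f}$. If $\gamma=1$, then $c=1$ for both $\psi$ and $\psi^{-1}$, contradicting the non-zero pairing into $\Lambda(-2)$ from (b). So $\gamma\neq1$, its trace is $\pm1$, and $c=\pm q^f$. This proves (d). ∎

## 5. Neighbourhoods of CM points

Let $C$ be the completed algebraic closure of $F$. Let $\mathcal E_b$ be the bundle attached to $b$ on the Fargues–Fontaine curve, and $A_b$ the extension by zero of $\pi_b$ to $\mathrm{Bun}_G$. Write $T_\lambda$ for the Hecke operator of $V^\lambda$. By [FS, IX.2],
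$$(T_\lambda A)_{b'}=R\Gamma(Gr,IC_\lambda\otimes A|_{Gr}),$$
where $Gr$ classifies modifications of $\mathcal E_{b'}$. The group $W$ acts by transport of structure, and its action on $\mathcal E_b$ commutes with $G_b(F)$. The sign convention for the type of a modification plays no role, since we use the same one for $G$ and $S$.

We construct all maps with coefficients modulo $\ell^n$, taking $\ell$ large. Hecke operators preserve admissibility [FS, IX.2.2]. So the invariants of a stalk under an open pro-$p$ group form a perfect complex over the $\ell$-adic integers. We may therefore pass to the limit and invert $\ell$, and do so without further comment.

### 5.1. A fundamental domain

Choose $\pi^\flat\in C^\flat$ with $(\pi^\flat)^\sharp=\varpi_E$. Let $(R,R^+)$ be strictly totally disconnected over $C^\flat$. Put
$$\bar R=R^+/R^{\circ\circ},\quad\mathbb A=W_{O_F}(R^+)[\varpi_E],\quad v=\varpi_E/[\pi^\flat],\quad v'=\sigma(v)^{-1}.$$
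Put $\xi=1-v^e$ and $\xi'=1-v'^e$, and form the $\varpi_E$-adic completions
$$D_0=\mathbb A[v^{\pm1}]^\wedge,\qquad D_{01}=D_0[1/\xi]^\wedge,\qquad D_1=\mathbb A[v,v',1/\xi\xi']^\wedge.$$

The annulus $|v|,|v'|\le1$ is a fundamental domain for Frobenius. The leg $\xi=0$ lies on the boundary circle $|v|=1$, which has ring of definition $D_0$. The ring $D_1$ describes the annulus minus the residue discs of $\xi\xi'=0$. So the curve, base changed to $E$, is glued from these two pieces along restriction and $\sigma^{-1}:D_1\to D_{01}$.

There is a reduction map $D_{01}\to\bar R[v^{\pm1},1/\xi]$. For $u\in D_1$, the reduction of $u$ is regular at $0$, and that of $\sigma^{-1}u$ is regular at $\infty$. Checking on generators gives
$$\bar u(0)=\overline{\sigma^{-1}u}(\infty)^q. \tag{5.1}$$

**Lemma 5.1.** *The map $D_1\oplus D_0\to(D_{01}/\varpi_E)^2$, $(u,u_0)\mapsto(u-u_0,\sigma^{-1}u-u_0)$, is surjective.*

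*Proof.* The elements $[y]v^i/\xi^n$ and $[y]v'^i/\xi'^n$ produce arbitrary polar parts in the first and second coordinates respectively. It remains to write $[x]v^n$ as $u-\sigma^{-1}u$ modulo $\varpi_E$, with $u$ free of poles.

For $n\ge0$ take $u=[y^q]v^n$. The equation is $y^q-cy=x$, with $c\in R^+\cap R^\times$. It is finite étale over $R$ and monic over $R^+$, so it has a solution in $R^+$. For $n<0$ take $u=[y^q]v'^{-n}$. The equation is $cy^q-y=x$ with $c$ topologically nilpotent, and iteration solves it. ∎

Let $g:\mathcal E_b\dashrightarrow\mathcal E_{b'}$ be a modification of $S$-bundles over $C$ of type $\lambda$. These modifications form an $S(F)$-torsor.

The two boundary Gauss norms are $\tau$-invariant, and $\prod_i(\tau^i\alpha)(g)=1$. So $\alpha(g)$ has norm $1$ for both. By the expansion in Teichmüller monomials, a function on the annulus of norm at most $1$ for both lies in $\mathbb A[v,v']^\wedge$. Hence $\alpha(g)\in D_1^\times$, and $g$ normalizes $\mathcal J(D_1)$.

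On the circle, $\alpha(g)$ is a unit of $D_0$ times powers of the $v-\zeta$, for $\zeta\in\mu_e$. Its reduction defines the map $\bar g$ of §4.2. The relation between $\bar g(0)$ and $\bar g(\infty)$ follows from (5.1).

### 5.2. The ball and its torsor

Let $B_\lambda\subset Gr_\lambda$ be the $\mathcal J(D_0)^\tau$-orbit of the point defined by $g$. Since $p\nmid e$, this group maps onto $\mathcal J(D_0/(v-1)^n)$. The subring $D_0/(v-1)^n$ of $B_{dR}^+/(v-1)^n$ has graded pieces $R^{\sharp+}\subset R^\sharp$.

Filter the product of the root groups with $\alpha(\lambda)>0$ by a central series and by powers of $v-1$. This exhibits the standard open chart of $Gr_\lambda$ as a tower of $d(\lambda)$ torsors under the affine line. It exhibits $B_\lambda$ as an open subtower of torsors under the closed unit disc. Reduction gives a map $B_\lambda(R,R^+)\to\bar B_\lambda(\bar R)$ that respects this tower.

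Define
$$U_\lambda=\{h\in\mathcal J(D_1)^\tau:\ h=\sigma_{b'}^{-1}h\text{ over }D_{01},\ \ hg\in\mathcal J(D_0)^\tau g\,\mathcal J(D_0)^\tau\}.$$
For $h\in U_\lambda$, the element $hg$ is a modification $\mathcal E_b\dashrightarrow\mathcal E_{b'}$ of $G$-bundles. It defines a point of $B_\lambda$.

**Lemma 5.2.** *The map $U_\lambda\to B_\lambda$ is a $J_b$-torsor. Reduction gives a map $U_\lambda(R,R^+)\to Z_\lambda(\bar R)$ compatible with $J_b$, $J_{b'}$, $S(F)$ and $W$.*

*Proof.* Let $h_1\in\mathcal J(D_0)^\tau$, and put $\gamma=g^{-1}h_1g$. To lift $h_1g$, we need $h'\in\mathcal J(D_1)^\tau$ and $h_2\in\mathcal J(D_0)^\tau$ with
$$h'=\sigma_b^{-1}h'=\gamma h_2\quad\text{over }D_{01}.$$
Then $h=gh'g^{-1}$ is a lift.

The group $\mathcal J(D)$ has a complete filtration with graded pieces $\mathbf W\otimes_{\bar k}D/\varpi_E$, where $\mathbf W$ is finite dimensional. Each $\mathbf W$ has a $\sigma_b$-fixed basis. Lemma 5.1 solves the equations on each graded piece, and averaging makes the solution $\tau$-invariant. Successive approximation gives $h'$ and $h_2$.

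Two lifts of the same point differ by an automorphism of $\mathcal E_b$ lying in $\mathcal J(D_1)$, hence by a section of $J_b$. The reduction lands in $Z_\lambda$ by (5.1). It is equivariant by construction. For $W$, note that $w(v)/v$ reduces to $1$. ∎

The same fibre argument shows that a Frobenius-invariant $h\in\mathcal J(D_1)^\tau$ lies in $U_\lambda$ whenever $hg$ is meromorphic and defines a point of $B_\lambda$.

### 5.3. Lifting cohomology classes

The balls, their torsors, and the products and closed subspaces used below have the following valuative property. A point over $(K,O_K)$ extends to $(K,K^+)$ exactly when its reduction does. This is clear for the disc, and it passes through towers and pro-finite étale covers.

**Lemma 5.3.** *For such a space $B$ with reduction $\bar B$, there are maps $\mathrm{sp}^*:H_c^*(\bar B,\mathcal L)\to H_c^*(B,\mathcal L)$, compatible with products and with pullback along proper maps. They commute with integration along a disc torsor that reduces to a $\mathbb G_a$-torsor.*

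*Proof.* The canonical compactification $B^c$ has $B^c(R,R^+)=B(R,R^\circ)$ [S1, §18]. Let $\bar B^c$ be a projective closure of $\bar B$. Locally dividing by the largest projective coordinate extends reduction to a map $B^c(R,R^+)\to\bar B^c(\bar R)$.

The usual specialization maps of étale sites descend to a morphism of topoi from $B^c$ to $\bar B^c$. By the valuative property, the preimage of $\bar B$ is $B$. Pulling back the extension by zero of $\mathcal L$ defines $\mathrm{sp}^*$, with the stated functoriality.

Let $\bar Y\to\bar B$ be a $\mathbb G_a$-torsor. Every compactly supported class on $\bar Y$ is the product of a class from $\bar B$ with the cycle class $c$ of a section. The class $\mathrm{sp}^*c$ has support proper over $B$. By the projection formula, it suffices to show that it has integral $1$ on each geometric fibre. On the disc with coordinate $y$, it is the boundary of the Kummer class of $y$ on $|y|=1$. This is the image of the class of the origin, which has integral $1$. ∎

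Let $\Theta(b,\lambda)$ be the line attached by $\theta$ to the $S(F)$-torsor of modifications $g$. These lines compute the Hecke operators for $S$, and they form a system $\Theta$.

**Proposition 5.4.** *There are non-zero $W$-equivariant maps*
$$\iota_\lambda:\Theta(b,\lambda)\otimes\mathcal G(b,\lambda)\to\operatorname{Hom}_{G_{b'}(F)}\big(\pi_{b'},H^0(T_\lambda A_b)_{b'}\big).$$
*For admissible pairs, $m\circ\iota_\lambda\iota_\mu$ equals $\iota_{\lambda+\mu}$ composed with the product. In type (i), $\iota_\lambda\iota_\mu$ lies in the Cartan summand of $T_\lambda T_\mu A_b$.*

*Proof.* By Lemma 5.2, a $J_b$-map from $\eta_b$ to the stalk at $b$ of a complex $A$ gives a map $\mathcal L\to A|_{B_\lambda}$. Extension by zero then gives
$$H_c^d(\bar B_\lambda,\mathcal L)(d/2)\xrightarrow{\mathrm{sp}^*}H_c^d(B_\lambda,\mathcal L)(d/2)\to H^0(T_\lambda A)_{b'},$$
naturally in $A$. Take $A=A_b$. Proposition 4.1(a) and Frobenius reciprocity give $\iota_\lambda$. The factor $\Theta$ records the dependence on $g$. Equivariance holds by transport of structure.

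The representation $\eta_b$ is a direct summand of $\pi_b|_{J_b}$. So we can restrict back to $H^d(B_\lambda,\mathcal L)$ and pair with $\mathrm{sp}^*H_c^d(\bar B_\lambda,\mathcal L^\vee)$. By Lemma 5.3 the result is the pairing of Proposition 4.1(b). Hence $\iota_\lambda\neq0$.

The composite $\iota_\lambda\iota_\mu$ is extension by zero from the open subset $B_{\lambda,\mu}=U_\lambda\times^{J_{b+\mu}}B_\mu$ of the convolution Grassmannian. Put $\nu=\lambda+\mu$ and $g_\nu=g_\lambda g_\mu$. The points of $B_{\lambda,\mu}$ are the pairs $(ug_\lambda,\,ug_\lambda u'g_\mu)$, with $u,u'$ in the root groups of $\mathcal J$ that are positive on $\lambda,\mu$ respectively.

In type (i), $g_\lambda u'g_\lambda^{-1}$ lies in $\mathcal J$ at the leg. So $B_{\lambda,\mu}$ maps isomorphically to $B_\nu$. It misses all smaller Schubert varieties, which proves the last assertion.

In type (ii), write $u=n\,x_\alpha(y)$ and $u'=n'x_{-\alpha}(y')$, where $n,n'$ involve only roots positive on $\nu$. After scaling $y'$ by a unit, the second point becomes
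$$n''\,x_\alpha(y)\,x_{-\alpha}\big(y'/(v-1)\big)\,g_\nu,\qquad n''\in\mathcal J.$$
Since $\alpha(\nu)=0$, it lies in $Gr_{\le\nu}$ exactly when $y'=0$. That locus $Y$ is a disc bundle over $B_\nu$ with coordinate $y$, and it reduces to $\bar Y$. The map $m$ is restriction to $Y$ followed by integration.

In both types, the remark after Lemma 5.2 shows that composing modifications lands in $U_\nu$ over this locus. Its reduction is the product of §4.2. Lemma 5.3 now gives the formula. ∎

## 6. The totally ramified case

Put $\varphi=\varphi^K(\pi)$. Since $G^0=S$ and $p\nmid|\Omega|$, the centralizer of $\varphi(P)$ is $\hat S$. By (F1) we may write $\varphi^{FS}(\pi)=\delta\varphi$, with $\delta\in Z^1(W/P,\hat S)$. The two parameters are conjugate exactly when $\delta$ is a coboundary.

**Proposition 6.1.** $\ \mathcal G\cong\langle\delta\rangle\otimes\bigotimes_O\mathcal K_O$.

*Proof.* *Step 1: the spectral action.* The parameters conjugate to $\varphi$ on $P$ form an open and closed substack $[Z^1(W/P,\hat S)/\hat S]$ of the stack of parameters. Each $\lambda\in X$ defines a line bundle on it.

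Through the spectral action [FS, X.1.1], these line bundles give auto-equivalences $t_\lambda$ of the corresponding summand of $D(\mathrm{Bun}_G)$. We have
$$T_V=\bigoplus_\lambda V_\lambda\otimes t_\lambda,$$
compatibly with tensor products. An element $w$ acts by $\varphi(w)\otimes u_w$, where $u_w:t_\lambda\to t_{w\lambda}$ comes from the universal cocycle.

Each $t_\lambda A_0$ is a shift of an irreducible supercuspidal on one basic stratum. Indeed, it is admissible, supercuspidal and supported on basic strata [FS, X.2]. It is indecomposable, so all its constituents are isomorphic. Like $A_0$, it has only scalar endomorphisms and none of negative degree. Mapping its top constituent to its bottom constituent shows that it has length one.

Since $\iota_\lambda\ne0$, every $A_b$ is isomorphic to some $t_{\lambda'}A_0$. So $\iota_\lambda$ defines a line in
$$\bigoplus_{\lambda'}V^\lambda_{\lambda'}\otimes\operatorname{Hom}(A_{b+\lambda},t_{\lambda'}A_b),$$
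where we keep only the terms with $t_{\lambda'}A_b\cong A_{b+\lambda}$. Wild inertia acts trivially on $\mathcal G$. It therefore acts on this line by $\lambda\circ\varphi$.

*Step 2: only $\lambda'=\lambda$ occurs.* We use Kostant's form of the Plücker relations. Fix a positive definite invariant form on $X$, and let $\mathrm{Cas}\in\hat{\mathfrak g}\otimes\hat{\mathfrak g}$ be its Casimir tensor. By Proposition 5.4, $\mathrm{Cas}$ acts on $\iota_\lambda\iota_\lambda$ by $(\lambda,\lambda)$.

The root terms of $\mathrm{Cas}$ change the character of $P$ on the first factor. So the toral term alone acts by $(\lambda,\lambda)$. Thus $(\lambda',\lambda'')=(\lambda,\lambda)$ for all weights $\lambda',\lambda''$ occurring in the two factors. By Cauchy–Schwarz, a single weight $c(b,\lambda)\in\Omega\lambda$ occurs, and $c(b+\lambda,\lambda)=c(b,\lambda)$.

By Proposition 5.4, $c$ satisfies (3.1) for admissible pairs, hence for all pairs. It follows that $c(b+\mu,\lambda)-c(b,\lambda)$ has length at most $2|\mu|$. Also $c(b,n\lambda)=n\,c(b,\lambda)$. So $c$ is independent of $b$, and linear.

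A linear map with $c(\lambda)\in\Omega\lambda$ for all $\lambda$ is an element of $\Omega$. It fixes $\varphi|_P$, so it is the identity.

*Step 3: comparison.* We now have an isomorphism of systems
$$\Theta\otimes\mathcal G\cong\mathcal E(\varphi)\otimes\mathcal T,\qquad\mathcal T(b,\lambda)=\operatorname{Hom}(A_{b+\lambda},t_\lambda A_b).$$

For $\lambda\in\ker(X\to X_\Gamma)$, the line bundle of $\lambda$ is trivialized by a product of the $u_w$. Normalize the trivialization to have value $1$ at $\delta$. Functions on the stack act on our objects by evaluation at $\delta$. So the resulting isomorphisms are canonical and multiplicative, and under them $u_w$ is the scalar $(w\lambda)(\delta(w))$. Identifying $A_b$ with $t_bA_0$ gives $\mathcal T\cong\langle\delta\rangle$.

The same argument for the torus gives $\Theta\cong\langle\varphi_\theta\rangle$. Now apply Lemma 3.3(a). ∎

**Theorem 6.2.** *Theorem A holds if $S/Z(G)$ is anisotropic over $\breve F$.*

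*Proof.* By Propositions 4.1 and 6.1 and Lemma 3.2, it remains to show that $\mathcal G_O\cong\mathcal K_O$ for ramified $O$.

Both systems depend only on the root lines in $O$, their filtrations and Galois action, and the leading terms of the $a_\alpha$. They are therefore pulled back from the corresponding systems for $S_O\subset G_O=\operatorname{Res}_{F_{\pm\alpha}/F}\mathrm{PGL}_2$, with a character having the same $a_\alpha$. If the rank one group of $\pm\alpha$ in $G$ is non-split, the index $b$ is translated by the non-trivial class of $B(S_O)$.

These data involve only $W/P$, residue fields and tame class field theory. We may therefore replace $F$ by a $p$-adic field with the same residue field. Then $\varphi^{FS}=\varphi^K$ for $\mathrm{PGL}_2$, by [FS, I.9.6] and [OT, Thm. 1.1].

Both parametrizations respect Weil restriction; for $j_\chi$ see [K2, App. B.3]. So $\delta$ is trivial for $G_O$. Proposition 6.1, applied to $G_O$, gives $\mathcal G_O\cong\mathcal K_O$. ∎

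## 7. Smith localization and the twisted Levi embedding

In this section $\Lambda=\overline{\mathbb F}_\ell$, with $\ell$ odd, and $Z(G)$ is still an induced torus. Let $s$ be an element of order $\ell$ in $S_1(F)$, where $S_1$ is an unramified torus with $Z_G(s)=Z_G(S_1)=:M$.

Let $\alpha$ be an orbit, under the Weyl group of $M$, of roots outside $M$. Then $\alpha(s)$ is a primitive $\ell$-th root of unity in $F_\alpha$, so $q_\alpha\equiv1\pmod\ell$. If $\alpha$ is symmetric, then $F_\alpha/F_{\pm\alpha}$ is unramified and $q_{\pm\alpha}\equiv-1$.

Hence the characters $\chi_\alpha=|\cdot|_{F_\alpha}^{1/2}\bmod\ell$ are $\chi$-data with values $\pm1$. Let $j:{}^LM\to{}^LG$ be the embedding that [K2, §6.1] attaches to them.

An *excursion function* is a function $\mathsf f(\varphi)=\xi^*(\varphi(w_1)\otimes\dots\otimes\varphi(w_n))\xi$. Here $\xi$ and $\xi^*$ are a $\hat G$-invariant vector and covector in a tensor product of representations of ${}^LG$. Such a function defines an element of the Bernstein centre [FS].

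The next result is a form of modular functoriality [TV, Fe] in which the dual homomorphism is determined on all of $W$.

**Proposition 7.1.** *Let $\Pi$ be a smooth $\Lambda$-representation of $G(F)$. On the Tate cohomology $\hat H^*(\langle s\rangle,\Pi)$, the operators $\mathsf f$ and $j^*\mathsf f$ differ by a nilpotent operator.*

*Proof.* For a bounded complex $K$ with an action of $\langle s\rangle$, on a stack where $s$ acts trivially, let $K^t$ be its Tate construction. It is a module over the 2-periodic ring $\mathbf k=\Lambda^t$.

We use the localization theorem [Fe, §§3–4]. For a proper diamond of finite dimension with an action of $\langle s\rangle$, restriction to the fixed locus induces an isomorphism on the Tate cohomology of global sections. By the Iwasawa decomposition, the fixed locus of $s$ in $Gr_G$ is $Gr_M$.

*Step 1: localization.* Since $s$ is central in $M$, it acts on complexes pulled back from $\mathrm{Bun}_G$ to $\mathrm{Bun}_M$, and likewise for local Hecke stacks. Let $\Psi(V)$ be the Tate construction of the pullback of the Satake sheaf $S_V$.

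Choose a parabolic subgroup with Levi factor $M$ over an unramified extension. Restriction to the zero section maps the constant term of $S_V$ to its pullback, compatibly with convolution. Localization in the fibres gives
$$\Psi(V)\cong S^M_{V|\hat M}[-\deg]\otimes\mathbf k,$$
where $\deg$ is the usual locally constant shift [FS, VI.7, VI.9].

Localization on the Grassmannians now shows that $\Psi$ is monoidal, and that
$$(T_VA|_{\mathrm{Bun}_M})^t\cong\Psi(V)*_{\mathbf k}(A|_{\mathrm{Bun}_M})^t$$
for bounded $A$. This isomorphism is compatible with composition and with $W$.

Only the parity of $\deg$ matters, and $W$ preserves it. The associated signs therefore cancel between the first and last maps of an excursion operator.

*Step 2: leading terms.* There are no negative extensions between perverse sheaves $K,K'$. So every map $K\otimes\mathbf k\to K'\otimes\mathbf k$ is defined uniquely over $\tau^{\le0}\mathbf k$. Base change along $\tau^{\le0}\mathbf k\to\Lambda$ gives its *leading term* $K\to K'$. Leading terms respect composition and convolution.

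The leading terms of the Weil descent data on $\Psi$ thus make $V\mapsto V|_{\hat M}$ a $W$-equivariant monoidal functor. This defines an L-embedding $j':{}^LM\to{}^LG$ extending $\hat M\subset\hat G$.

The kernels $\Psi(V_i)$ define an operator $\mathsf f$ on $A'^t$, naturally in the $\langle s\rangle$-equivariant sheaf $A'$ on $\mathrm{Bun}_M$. Suppose first that $s$ acts trivially on $A'$. Then the operator is defined over $\tau^{\le0}\mathbf k$. On stalk cohomology it is determined by its action in degree $0$, so it equals its leading term $j'^*\mathsf f$.

A general $A'$ has a finite filtration by powers of $s-1$. By the long exact sequences, $\mathsf f-j'^*\mathsf f$ is nilpotent on stalk cohomology. Apply this to the pullback of the extension by zero of $\Pi$. This proves the proposition with $j'$ in place of $j$.

*Step 3: $j'$ is conjugate to $j$.* Write $j'=zj$ with $z\in Z^1(W,Z(\hat M))$. Give $X=X^*(\hat T)$ the pinned action of ${}^LM$. Suppose $\lambda$ is $M$-dominant and fixed by $w$.

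The cell $Gr_{M,\lambda}$ is open in $Gr_{G,\le\lambda}\cap Gr_M$. On it, the Satake sheaves of $G$ and $M$ have Tate twists $d_G(\lambda)/2$ and $d_M(\lambda)/2$. So $j'(w)$ acts on the extremal line $V_\lambda^\lambda$ by $|w|^{(d_G(\lambda)-d_M(\lambda))/2}$.

By [K2, Prop. 6.9], the restriction of $j$ to $\hat T\rtimes W$ is the Langlands–Shelstad embedding with $\chi_\alpha=|\cdot|^{1/2}$ outside $M$ and $\chi_\alpha=1$ inside $M$. Formula (3.2) holds integrally, and Lemma 3.3(c) shows that $j(w)$ acts by the same scalar.

Any $w$-fixed weight is a difference of $w$-fixed $M$-dominant weights. Thus $\lambda(z(w))=1$ whenever $w\lambda=\lambda$. By Shapiro's lemma, the class of $z$ vanishes on every permutation submodule of $X$. This holds for $W$ and for $I$.

The lattice spanned by a stable Weyl facet is a permutation module. Indeed, it is an extension of a span of fundamental coweights by $X_*(Z(G))$, and extensions of permutation lattices split. Inertia preserves a chamber. So $z$ is unramified in $H^1(W,\hat T)$, and is given by a character of $(X_I)^\sigma$.

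Given an element of $(X_I)^\sigma$, let $X_1$ be the lattice spanned by the $\Gamma$-stable facet containing its average. This facet is a face of an $I$-stable chamber. Hence $(X_1)_I$ is saturated in $X_I$, and it contains our element. Therefore $z$ is trivial in $H^1(W,\hat T)$.

Finally, $\hat T^\Gamma\to(\hat T/Z(\hat M))^\Gamma$ is onto. So $z$ is already trivial in $H^1(W,Z(\hat M))$. ∎

## 8. Proof of Theorem A

Suppose there is a counterexample. Among all of them, over all fields, choose one with minimal semisimple rank, and then with minimal $|\Omega_\pi|$. The reductions of §2.2 increase neither number. Let $S^{ur}$ be the maximal unramified subtorus of $S$. By Theorem 6.2 it is not central.

Both parameters factor through one finite quotient of $W$. Since they are not conjugate, some excursion function $\mathsf f$ defined over $\overline{\mathbb Q}$ takes different values on them. These values remain different modulo every sufficiently large prime $\ell$. We will show that they are congruent.

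Use (F2) to replace $F$ by $F_n$, with $n$ a large prime. This preserves the finite quotient, the two values, and $\Omega_\pi$. The order of $\theta$ stays bounded independently of $n$.

Every non-trivial subtorus of $S^{ur}$ now has a rational element of prime order $\ell>n$. Indeed, the order of its group of $\mathbb F_{q^n}$-points is divisible by a cyclotomic value $\Phi_{dn}(q)$, and Zsigmondy's theorem applies. We may take all the characters in the Yu datum to have finite order prime to such an $\ell$.

**Case 1: $\Omega_\pi\ne1$.** Choose $1\ne u\in\Omega_\pi$. It acts non-trivially on $S^{ur}$, because the centralizer of $S^{ur}$ in $G^0$ is $S$. Choose $\ell$ using the subtorus $(u-1)S^{ur}$. There is then a character $\epsilon$ of $S(F)$, of $\ell$-power order, that $u$ does not fix.

The character $\theta_0\epsilon$ is non-singular and has a smaller stabilizer. So Theorem A holds for the representations attached to it. By the Deligne–Lusztig character formula, $\theta_0$ and $\theta_0\epsilon$ give the same Brauer character. Hence one of those representations, $\pi'$, shares a constituent with $\pi$ modulo $\ell$. Therefore
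$$\mathsf f(\varphi^{FS}(\pi))\equiv\mathsf f(\varphi^{FS}(\pi'))=\mathsf f(\varphi^K(\pi'))\equiv\mathsf f(\varphi^K(\pi)),$$
a contradiction.

**Case 2: $\Omega_\pi=1$.** Now $\pi=\operatorname{c-Ind}_K^{G(F)}(\kappa\otimes\omega)$. Choose $s$ of large prime order $\ell$ in $(S^{ur}\cap G_{der})^\circ(F)$. Since $\ell$ is large, $M=Z_G(s)$ is the centralizer of a subtorus of $S^{ur}$ containing $s$. It is a proper subgroup, and no root outside $M$ is ramified.

Intersect the twisted Levi sequence with $M$, restrict its characters, and merge repeated terms. By coprimality, the group of the resulting Yu datum is $K_M=Z_K(s)$. We compute the character of $\kappa\otimes\omega$ at $sh$, for $h\in K_M$ that is $\ell$-regular in a sufficiently large finite quotient.

*The depth-zero factor.* Apply the Deligne–Lusztig character formula, in the form of [K1, §3.4], to $\kappa$. Group its terms by the conjugates of $S$ that contain $s$. Since $\theta_0$ kills elements of order $\ell$, this expresses $\operatorname{tr}\kappa(sh)$ as a sum of Deligne–Lusztig characters of the centralizer of $s$, evaluated at $h$.

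Each term is non-singular, so it is the character of an actual representation up to sign. The sign is the same for all terms, because the tori have the same split rank. One of the terms is the representation $\kappa_M$ attached to $(S,\theta_0)$.

*The Weil factor.* Split the symplectic space into its $s$-fixed part and the complement $V'$. This gives $\omega|_{K_M}=\omega_1\otimes\omega_2$, where $\omega_2$ is the Weil representation of $V'$. The element $s$ acts trivially in $\omega_1$.

The centralizer of $s$ in $\mathrm{Sp}(V')$ is a product of general linear and unitary groups, and $sh$ has no fixed vector in $V'$. By [G], $\operatorname{tr}\omega_2(sh)=\pm\epsilon(h)$, for a constant sign and a sign character $\epsilon$ of $K_M$. By the trace formulas of §2.1, $\epsilon|_{S(F)}$ is the part of $\epsilon_\sharp$ coming from roots outside $M$.

Thus $h\mapsto\operatorname{tr}(\kappa\otimes\omega)(sh)$ is, up to one overall sign, the character of a representation containing
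$$\rho_M=\kappa_M\otimes\epsilon\,\omega_1.$$

*The Kaletha parameters.* The representation $\rho_M$ is a Yu type for $M$. The factor $\epsilon$ cancels the part of $\epsilon_\sharp$ outside $M$, and all ramified roots lie in $M$. So §2.1 attaches to $\rho_M$ the same character $\theta$, and the same $\chi$-data on the roots of $M$.

Lift the $\chi$-data of §7 to characteristic zero, with values $\pm1$. On roots outside $M$, they differ from those of §2.1 only by unramified characters at asymmetric roots. This difference has no effect, because $\alpha(S(F))$ consists of units [K2, §3.2]. By [K2, Prop. 6.9],
$$\varphi^K(\pi)\sim j\circ\varphi^K(\pi_M)$$
for every summand $\pi_M$ of $\operatorname{c-Ind}_{K_M}^{M(F)}\rho_M$. In particular $\pi_M$ is non-singular. By minimality, Theorem A holds for it.

*Tate cohomology.* The following argument is a special case of Cotner's lower bound [C]. The representation $\kappa\otimes\omega$ is defined over an unramified extension of $\mathbb Q_\ell$. Let $L$ be a stable lattice over its ring of integers. The Herbrand quotient formula, applied to each eigenspace of $h$, shows that $\operatorname{tr}(sh\mid L)$ is the Brauer character of
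$$\hat H^0(\langle s\rangle,L)-\hat H^1(\langle s\rangle,L).$$
Both groups embed in $\hat H^*(\langle s\rangle,\bar L)$. Hence every constituent of the reduction of $\rho_M$ occurs there.

Put $\Pi=\operatorname{c-Ind}_K^{G(F)}\bar L$. The identity double coset shows that $\operatorname{c-Ind}_{K_M}^{M(F)}\hat H^*(\langle s\rangle,\bar L)$ is a summand of $\hat H^*(\langle s\rangle,\Pi)$. So the latter shares an irreducible subquotient with the reduction of some $\pi_M$.

On this subquotient, $\mathsf f$ and $j^*\mathsf f$ act by scalars. These scalars agree by Proposition 7.1. Therefore
$$\mathsf f(\varphi^{FS}(\pi))\equiv\mathsf f(j\circ\varphi^{FS}(\pi_M))=\mathsf f(j\circ\varphi^K(\pi_M))=\mathsf f(\varphi^K(\pi)).$$
This is the required contradiction, and Theorem A is proved. ∎
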